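# Correlation asymptotics for arbitrary observables on Young towers, with applications to billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruin, Melbourne and Terhesiu found the leading term of the correlation function of a slowly mixing nonuniformly hyperbolic map, for observables supported in the uniformly hyperbolic region. We remove the support condition and sharpen the error. On any one-sided or two-sided Young tower with tails $O(n^{-\beta})$, $\beta>1$, correlations agree with those of an explicit regenerative process up to $O(n^{-\beta})$, and this error is optimal. We deduce explicit asymptotics for all Hölder observables for the stadium, billiards with cusps and Bunimovich flowers, and the exact mixing rate of Hu–Vaienti maps.

## 1. Introduction

### 1.1 Setting

Let $f$ preserve a probability measure $\mu$ on $M$. Write
$$v_0=v-\int v\,d\mu,\qquad \rho_{v,w}(n)=\int v_0\;w_0\circ f^n\,d\mu .$$

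We assume that $f$ is *modelled by a Young tower*, in a sense that covers both settings of [BMT, §2 and §7.1]. There are a set $Y\subset M$ with a probability measure $\mu_Y$, a countable partition $\alpha$ of $Y$ into sets of positive measure, and an integrable function $\varphi:Y\to\mathbb Z^+$, constant on partition elements, such that:

* $F=f^\varphi$ maps $Y$ to $Y$ and preserves $\mu_Y$;
* the $\alpha$-itinerary under $F$ has the law of the itinerary of a full-branch Gibbs–Markov map $\bar F:\bar Y\to\bar Y$ under its invariant measure;
* with $\bar\varphi=\int\varphi\,d\mu_Y$,
$$\int_M v\,d\mu=\bar\varphi^{-1}\int_Y\sum_{0\le \ell<\varphi}v\circ f^\ell\,d\mu_Y.\tag{1}$$

The tower is *one-sided* if $F=\bar F$. Put $d=\gcd\varphi$. Let $\Delta=\{(y,\ell):0\le\ell<\varphi(y)\}$, with its normalised measure $\mu_\Delta$ and projection $\pi(y,\ell)=f^\ell y$.

Fix $\theta\in(0,1)$. Let $\mathcal H$ be the space of bounded measurable $v:M\to\mathbb R$ for which there is a constant $|v|_{\mathcal H}$ with
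$$|v(f^\ell F^my)-v(f^\ell F^my')|\le |v|_{\mathcal H}\,\theta^m\qquad(0\le \ell<\varphi(F^my))\tag{2}$$
whenever the itineraries of $y$ and $y'$ agree in positions $0,\dots,2m$. Put $\|v\|=|v|_\infty+|v|_{\mathcal H}$. This space contains the one-sided and two-sided dynamically Hölder observables of [BMT]. In the examples below it therefore contains the Hölder observables [BMT, Propositions 2.3 and 7.3].

A *Chernov–Markarian–Zhang (CMZ) structure* consists in addition of a set $X\supset Y$, with first return time $h$ and first return map $f_X$, such that $F=f_X^\sigma$ and $\varphi=\sum_{i<\sigma}h\circ f_X^i$. As in [BMT], it includes the assumption that $f$ is mixing.

### 1.2 Previous results

Suppose $\mu_Y(\varphi>n)=O(n^{-\beta})$ with $\beta>1$. Young's method [Y] gives $\rho_{v,w}(n)=O(n^{1-\beta})$. Extending work of Sarig [S] and Gouëzel [G], Bruin, Melbourne and Terhesiu [BMT, Theorems 3.1 and 7.4] proved that, for CMZ structures and dynamically Hölder $v,w$ **supported in $X$**,
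$$\rho_{v,w}(n)=\bar\varphi^{-1}\sum_{j>n}\mu_Y(\varphi>j)\int v\,d\mu\int w\,d\mu+O(\gamma_n+\zeta_\beta(n)).\tag{3}$$
They also proved $\rho_{v,w}(n)=O(\gamma_n)$ when $\int v\,d\mu=0$. Here
$$\sigma_n=\int_{\{\varphi>n\}}\sigma\,d\mu_Y,\qquad \gamma_n=\sum_{j=0}^n(j+1)^{-\beta}\sigma_{n-j},\qquad
\zeta_\beta(n)=\begin{cases}n^{-\beta}&\beta>2,\\ n^{-2}\log (n+1)&\beta=2,\\ n^{2-2\beta}&\beta<2.\end{cases}$$

Vaienti and Zhang [VZ] give a related formula for planar systems, again for observables supported in $X$. Bálint and Komálovics [BK] removed the logarithmic losses in the applications of (3) to flowers and other systems; their lower bounds also require support in $X$. The support condition can be weakened to sufficiently fast decay away from $X$ ([BT], [BMT, §3]).

These results exclude observables that vary in the region responsible for slow mixing, such as the position of the particle in a stadium. For such observables in the stadium and in billiards with ordinary cusps, the best results I know are:

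* the bound $O(1/n)$ [CZ2];
* the statement $n\rho_{v,v}(n)\not\to0$ under a nondegeneracy condition [BG, BCD1];
* for cusps, the asymptotics of moments of Birkhoff sums [BCD2].

For Hu–Vaienti maps [HV], the rate is determined in [BMT] up to factors $n^{\pm\varepsilon}$. Sharp rates for a different family of multidimensional maps are in [EMV].

### 1.3 New results

A *weight* is a positive, nonincreasing, summable sequence $(\omega_n)_{n\ge0}$ with $\omega_n\le C\omega_{2n}$ and $\mu_Y(\varphi>n)\le C\omega_n$. The main example is $\omega_n=(n+1)^{-\beta}$. Every tower has a weight, for instance $\omega_n=\int\min\{1,\varphi/(n+1)\}^2d\mu_Y$.

Write $[z^n]G$ or $G_n$ for the coefficients of a power series $G$. Define
$$J_{v,w}(n)=\bar\varphi^{-1}\int_Y\sum_{0\le\ell<\varphi-n}v\circ f^\ell\;w\circ f^{\ell+n}\,d\mu_Y,$$
$$V_z=\sum_{0\le\ell<\varphi}z^{\varphi-\ell}\,v\circ f^\ell,\qquad W_z=\sum_{0\le \ell<\varphi}z^{\ell}\,w\circ f^\ell,$$
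$$\bar V(z)=\int V_z\,d\mu_Y,\quad \bar W(z)=\int W_z\,d\mu_Y,\quad p(z)=\int z^\varphi d\mu_Y,\quad u=\frac1{1-p}.$$

**Theorem 1.** *For every weight there is $C$ such that, for all $v,w\in\mathcal H$ and $n\ge0$,*
$$\Big|\int v\;w\circ f^n\,d\mu-J_{v,w}(n)-\bar\varphi^{-1}[z^n]\big(\bar V u\bar W\big)\Big|\le C\|v\|\|w\|\,\omega_n .$$
*For every $\beta>1$ there is an example with $\omega_n=(n+1)^{-\beta}$ in which the left side is at least $c\,\omega_n$ for all large $n$, with $c>0$.*

The subtracted expression is exactly what $\int v\;w\circ f^n\,d\mu$ would be if successive excursions from $Y$ were independent.

**Theorem 2.** *Suppose $f^d$ is ergodic, as holds when $f$ is mixing. Put $\Omega_n=\sum_{j\ge n}\omega_j$. For all $v,w\in\mathcal H$,*
$$|\rho_{v,w}(n)-J_{v_0,w_0}(n)|\le C\|v\|\|w\|\Big(\Omega_n^2+\omega_n\sum_{j\le n}\Omega_j\Big).$$
*For $\omega_n=(n+1)^{-\beta}$ the right side is $O(\zeta_\beta(n))$.*

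Each column of $\Delta$ contains exactly $\sigma$ points of $\pi^{-1}X$. So if $v,w$ are supported in $X$, then
$$J_{v_0,w_0}(n)=\bar\varphi^{-1}\sum_{j\ge n}\mu_Y(\varphi>j)\int v\,d\mu\int w\,d\mu+O(\sigma_n),$$
and (3) is a special case of Theorem 2. Even in that case Theorem 1 gives more, because it eliminates $\zeta_\beta$ from the error.

**Corollary 3.** *Assume a CMZ structure with $\mu_Y(\varphi>n)=O(n^{-\beta})$, $\beta>1$. Let $e(z)=(1+z+\dots+z^{d-1})/d$ and $U_n=\bar\varphi\,[z^n](ze^2u)$. If $v,w\in\mathcal H$ are supported in $X$, then*
$$\rho_{v,w}(n)=(U_n-1)\int v\,d\mu\int w\,d\mu+O(\|v\|\|w\|\gamma_n).$$
*If $\int v\,d\mu=0$, no support condition on $w$ is needed, even for two-sided towers.*

The next result has a main term that does not involve the tower. Put
$$E_n=\{x\in M: fx,\dots,f^nx\notin X\},\qquad h^*=\max_{i<\sigma}h\circ f_X^i.$$

**Theorem 4.** *Assume a CMZ structure with $\mu(h>n)=O(n^{-\beta})$, $\beta>1$, and the nonclustering condition*
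$$\varphi-h^*\in L^r(\mu_Y)\quad\text{for some }r>\beta.\tag{NC}$$
*Then there is $\delta>0$ such that, for all $v,w\in\mathcal H$,*
$$\rho_{v,w}(n)=\int_{E_n}v_0\;w_0\circ f^n\,d\mu+O(\|v\|\|w\|\,n^{1-\beta-\delta}).$$

For one-sided towers, all four statements hold for $w\in L^\infty(\mu)$, with $|w|_\infty$ in place of $\|w\|$.

In the next theorem, $f$ is the collision map of a billiard table $Q$ and $\mu$ is Liouville measure. The observables $v,w\in\mathcal H$ are continuous on the closed piece of phase space over each wall. In particular, they may be **any Hölder functions**.

**Theorem 5.**

**(a) Stadium.** *Let the semicircles have radius $1$ and the straight sides length $L$. Let $v_\pm$ and $w_\pm$ be the averages of $v_0$ and $w_0$ over the perpendicular vectors on the upper $(+)$ and lower $(-)$ straight side. Put*
$$c_L=\frac{4+3\log3}{4-3\log 3}\cdot\frac{L^2}{4(\pi+L)}.$$
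*Then*
$$\rho_{v,w}(n)=\frac{c_L}{2n}\sum_\pm v_\pm\,w_{\pm(-1)^n}+o(1/n).$$

**(b) Cusps.** *Consider a table of [CM] $(b=2)$ or of [Z] $(b>2)$. Write the walls of the cusp as $\{(s,\pm z_\pm(s))\}$, where $z_\pm(0)=0$ and $z_\pm'(s)\sim C_\pm s^{b-1}$ with $C_\pm>0$. Put*
$$\beta=\frac b{b-1},\qquad I=\int_{-\pi/2}^{\pi/2}\cos^{1/\beta}t\,dt,\qquad \Lambda(\psi)=\frac1I\int_{-\pi/2}^{\psi}\cos^{1/\beta}t\,dt,$$
$$\kappa=\frac{I^\beta}{b\,(C_++C_-)^{\beta-1}|\partial Q|}.$$
*Let $\psi$ be the angle of the outgoing velocity with the vertical, positive away from the vertex. Let $v_\pm(t)$ and $w_\pm(t)$ be the values of $v_0$ and $w_0$ at the vertex, on wall $\pm$, at angle $\psi=\Lambda^{-1}(t)$. Then*
$$\rho_{v,w}(n)=\frac{\beta\kappa}{2\,n^{\beta-1}}\sum_\pm\iint_{0<t<t'<1}\frac{v_\pm(t)\,w_{\pm(-1)^n}(t')}{(t'-t)^{2-\beta}}\,dt\,dt'+o(n^{1-\beta}).$$
*If there are several cusps of the same order, their contributions add.*

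**(c) Flowers.** *Consider a Bunimovich flower without straight sides, as in [CZ1] and [BK, §5]. Let the focusing arcs $\Gamma_i$, each shorter than a semicircle, have radii $r_i$ and be parametrised by arclength. Then*
$$\rho_{v,w}(n)=\frac1{8|\partial Q|\,n^2}\sum_i\frac1{r_i^2}\iint_{\Gamma_i\times\Gamma_i}|x'-x|\,v_0(x,\epsilon)\,w_0(x',\epsilon)\,dx\,dx'+o(n^{-2}),$$
*where $(x,\epsilon)$ is the tangent vector at $x$ with orientation $\epsilon=\operatorname{sign}(x'-x)$.*

Two effects here cannot be seen with observables supported in $X$.

* The leading term can depend on the parity of $n$. For the vertical coordinate $v$ in the stadium, $\rho_{v,v}(n)\sim(-1)^nc_L/n$.
* For $b>2$ the kernel $|t-t'|^{\beta-2}$ is strictly positive definite. Hence $n^{\beta-1}\rho_{v,v}(2n)$ has a positive limit unless $v_0$ vanishes identically at the vertex.

**Theorem 6.** *Let $f$ be a Hu–Vaienti map in $\mathbb R^k$ as in [BMT, §6.4], with $f(x)=x(1+|x|^\gamma+O(|x|^{\gamma'}))$ near $0$, where $0<\gamma<k$ and $\gamma'>\gamma$. Suppose the expansion can be differentiated once, so that $\det Df(x)=1+(k+\gamma+o(1))|x|^\gamma$. Then $\rho_{v,w}(n)=O(n^{1-k/\gamma})$ for $v$ Hölder and $w$ bounded. If $w$ is also continuous at $0$, then*
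$$\rho_{v,w}(n)=\big(v_0(0)w_0(0)+o(1)\big)\mu(E_n),\qquad \mu(E_n)\asymp n^{1-k/\gamma}.$$

The proofs use the operator renewal theory of [S, G] and the decomposition of correlations in [BMT, Appendix A]. The new steps are to compare the operator renewal sequence directly with the scalar one, and to retain $J$, which is an error term in [BMT] but becomes the main term after centring. The applications use known tower constructions and return time estimates, which are stated where needed.

## 2. Proof of Theorem 1

### 2.1 A Wiener lemma

By monotonicity and doubling, there is $\nu>0$ such that
$$\omega_{\lfloor n/k\rfloor}\le Ck^\nu\omega_n\quad(k\ge1),\qquad \sum_{j=0}^n\omega_j\omega_{n-j}\le C\omega_n .\tag{4}$$
Let $\mathcal A$ denote the power series, with coefficients in a Banach space, for which $\|G\|_\omega=\sup_n\|G_n\|/\omega_n<\infty$. By (4), $\|GH\|_\omega\le C\|G\|_\omega\|H\|_\omega$ for any bounded bilinear product.

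The following type of lemma is well known; compare [G].

**Lemma 7.** *If $G\in\mathcal A$ has coefficients in a unital Banach algebra and $G(z)$ is invertible for all $|z|\le1$, then $G^{-1}\in\mathcal A$.*

*Proof.* The function $G^{-1}$ is holomorphic in the disc and continuous on its closure. By the Bochner–Phillips extension of Wiener's lemma [BP], its coefficients are absolutely summable. So there is a polynomial $H$ such that $D=I-GH$ satisfies $\sum_n\|D_n\|\le\frac12$.

If $n_1+\dots+n_k=n$, then some $n_i\ge n/k$. Thus (4) gives $\|D^k\|_\omega\le Ck^{1+\nu}2^{-k}\|D\|_\omega$. Hence $G^{-1}=H\sum_{k\ge0}D^k\in\mathcal A$. ∎

### 2.2 The renewal operator

Increase $\theta$ if necessary so that it is also a distortion exponent for $\bar F$. Let $\mathcal B$ be the space of functions on $\bar Y$ that are Lipschitz in the symbolic metric with parameter $\theta$. Let $R$ be the transfer operator of $\bar F$, and put $Pg=\int g$ and $R(z)g=R(z^\varphi g)$. We use three standard facts about full-branch Gibbs–Markov maps [AD, S, G].

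* **(G1)** $\|R^k-P\|_{\mathcal B}\to0$ exponentially.
* **(G2)** If $\psi$ depends only on the first $k$ symbols, then $\|R^k(\psi g)\|_{\mathcal B}\le C\|g\|_{\mathcal B}\int|\psi|$, with $C$ independent of $k$.
* **(G3)** $I-R(z)$ is invertible on $\mathcal B$ if $|z|\le1$ and $z^d\ne1$.

By (G2), if the event $A$ depends only on symbols before some time and $B$ only on symbols from that time on, then
$$\mathbb P(A\cap B)\le C\,\mathbb P(A)\,\mathbb P(B).\tag{5}$$

Put
$$\chi(z)=1-z^d,\qquad q=\frac{1-p}{\chi}=\sum_{d\mid n}\mu_Y(\varphi>n)z^n,\qquad T(z)=(I-R(z))^{-1}.$$

**Lemma 8.** *Both $\chi u=q^{-1}$ and $T-uP$ belong to $\mathcal A$.*

*Proof.* In the closed disc, $p(z)=1$ only if $z^d=1$, and at those points $q=\bar\varphi/d$. So $q^{-1}\in\mathcal A$ by Lemma 7.

Let $N(z)g=\sum_{d\mid n}z^nR(1_{\{\varphi>n\}}g)$. Then $N\in\mathcal A$ by (G2), and
$$R(z)=R-\chi N,\qquad PNP=qP.$$
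Let $\Pi=I-P$ and
$$G=(I-R(z))\Pi+NP\in\mathcal A .$$
Where $\chi\neq0$, we have $G=(I-R(z))(\Pi+\chi^{-1}P)$, which is invertible by (G3). Where $\chi=0$, we have
$$PG\Pi=0,\qquad PGP=(\bar\varphi/d)P,\qquad \Pi G\Pi=(I-R)\Pi.$$
At these points $G$ is block triangular, and it is invertible by (G1).

By Lemma 7, $G^{-1}\in\mathcal A$. Since $T=(\Pi+\chi^{-1}P)G^{-1}$, we get $\Pi T=\Pi G^{-1}\in\mathcal A$.

Applying $P$ to $(I-R(z))T=I$ gives $\chi PNT=P$. Substituting $T=PT+\Pi T$ gives $qPT+PN\Pi T=\chi^{-1}P$. Therefore
$$T-uP=(I-q^{-1}PN)\,\Pi T\in\mathcal A.\qquad∎$$

### 2.3 Observables of finite range

Apply (1) to $v\;w\circ f^n$, and sort the terms by the number $k$ of returns to the base of the tower. The case $k=0$ gives $J_{v,w}(n)$. Hence, for $|z|<1$,
$$\bar\varphi\sum_{n\ge0}z^n\Big(\int v\;w\circ f^nd\mu-J_{v,w}(n)\Big)=\sum_{k\ge1}\int_Y V_z\;z^{\varphi\circ F+\dots+\varphi\circ F^{k-1}}\;W_z\circ F^k\,d\mu_Y.\tag{6}$$

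Let $x=(x_j)_{j\in\mathbb Z}$ be the stationary two-sided extension of the itinerary process, with shift $S$ and expectation $\mathbb E$. Put $\varphi_{i,j}=\varphi(x_i)+\dots+\varphi(x_j)$, with empty sums equal to zero.

Given bounded functions $\mathsf v(x,\ell)$ and $\mathsf w(x,\ell)$ for $0\le\ell<\varphi(x_0)$, define
$$V=\sum_\ell z^{\varphi(x_0)-\ell}\mathsf v(x,\ell),\qquad W=\sum_\ell z^\ell\mathsf w(x,\ell),$$
$$\mathcal E(\mathsf v,\mathsf w)=\sum_{k\ge1}\mathbb E\big[V\,z^{\varphi_{1,k-1}}\,W\circ S^k\big]-u\;\mathbb EV\;\mathbb EW.$$

**Lemma 9.** *There are $C,K$ with the following property. If $\mathsf v$ depends only on $\ell$ and $x_{-m},\dots,x_m$, and $\mathsf w$ only on $\ell$ and $(x_j)_{j\ge-m}$, then*
$$\|\mathcal E(\mathsf v,\mathsf w)\|_\omega\le C(m+1)^K|\mathsf v|_\infty|\mathsf w|_\infty .$$

*Proof.* Assume $|\mathsf v|,|\mathsf w|\le1$. Call a series *controlled* if its $\omega$-norm is bounded by a fixed polynomial in $m$. Finite products of controlled series are controlled.

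Suppose that $G$ is a random polynomial with coefficients bounded by $1$ and degree at most $\varphi_{i,i+k-1}$. By (4),
$$\mathbb E|G_n|\le k\,\mu_Y(\varphi\ge n/k)\le Ck^{1+\nu}\omega_n.\tag{7}$$
Suppose $H$ is another such polynomial, whose degree bound involves a disjoint block of $k'$ consecutive symbols. Bound each coefficient by the indicator that its index is at most the degree bound. Then (5) and (4) give
$$\mathbb E|(GH)_n|\le C(kk')^{1+\nu}\omega_n.\tag{8}$$
The coefficients themselves may depend on any coordinates.

*Terms with $k\le2m$.* Apply (8) to $G=Vz^{\varphi_{1,k-1}}$ and $H=W\circ S^k$. The sum of these terms is controlled.

*Terms with $k=2m+1+r$, $r\ge0$.* Put
$$V^*=Vz^{\varphi_{1,m}},\qquad W^*=z^{\varphi_{0,m-1}}\,W\circ S^m.$$
Then $V^*\circ S^m$ depends only on $x_0,\dots,x_{2m}$, and $W^*$ only on $(x_j)_{j\ge0}$. So both are functions on $\bar Y$. Let $g=R^{2m+1}(V^*\circ S^m)$. The $k$-th term equals
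$$\mathbb E\big[V^*\,z^{\varphi_{m+1,m+r}}\;W^*\circ S^{m+1+r}\big]=\int_{\bar Y}R(z)^rg\cdot W^*.$$
Summing over $r$ gives
$$u\;\mathbb EV^*\,\mathbb EW^*+\int_{\bar Y}(T-uP)g\cdot W^*.$$
By (7) and (G2), $g$ is controlled as a $\mathcal B$-valued series and $W^*$ is controlled as an $L^1$-valued series. By Lemma 8, the last integral is controlled.

*Removing the stars.* By stationarity and $\chi u=q^{-1}$,
$$u\,(\mathbb EV^*\,\mathbb EW^*-\mathbb EV\,\mathbb EW)=q^{-1}\,\mathbb E\Big[V\,\frac{z^{\varphi_{1,m}}-1}{\chi}\Big]\mathbb EW^*+q^{-1}\,\mathbb EV\;\mathbb E\Big[\frac{z^{\varphi_{0,m-1}}-1}{\chi}\,W\circ S^m\Big].$$
Since $d$ divides $\varphi$, the two fractions are polynomials with coefficients in $\{0,-1\}$. Their degrees are at most $\varphi_{1,m}$ and $\varphi_{0,m-1}$ respectively. By (7), (8) and Lemma 8, the right side is controlled. ∎

### 2.4 General observables

For each word $a\in\alpha^{2m+1}$, choose a point $y_a\in Y$ whose itinerary begins with $a$. Put
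$$v^{[m]}(x,\ell)=v(f^\ell F^m y_{x_{-m}\cdots x_m}),$$
and define $w^{[m]}$ in the same way. By (2), $|v^{[m+1]}-v^{[m]}|\le\|v\|\theta^m$, and likewise for $w$. Bilinearity and Lemma 9 give
$$\|\mathcal E(v^{[m+1]},w^{[m+1]})-\mathcal E(v^{[m]},w^{[m]})\|_\omega\le C(m+2)^K\theta^m\|v\|\|w\|.$$
Summing, and using Lemma 9 for $m=0$, we obtain
$$\sup_m\|\mathcal E(v^{[m]},w^{[m]})\|_\omega\le C\|v\|\|w\|.$$

Fix $n$. The $n$-th coefficient on the right of (6) involves only $k\le n$, and at most $n$ products $v(f^\ell y)\,w(f^{\ell'}F^ky)$ for each $k$ and $y$. Substitute $F^my$ for $y$, which preserves $\mu_Y$. By (2), replacing $v,w$ by $v^{[m]},w^{[m]}$ then changes each product by $O(\theta^m)$. The same applies to the coefficients of $\bar V$ and $\bar W$.

Thus $[z^n]\mathcal E(v^{[m]},w^{[m]})$ converges to $\bar\varphi$ times the difference in Theorem 1. This proves the estimate.

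On a one-sided tower, $w(f^\ell y)$ is already a function of $\ell$ and $(x_j)_{j\ge0}$. We can then take $w^{[m]}=w$ for all $m$, and only $|w|_\infty$ enters.

### 2.5 Optimality

Let $Y=\{1,2,\dots\}^{\mathbb N}$ carry the Bernoulli measure with weights $p_k\propto k^{-\beta-1}$. Let $\varphi(x)=x_0$ and $M=\Delta$. Then $d=1$ and $q_n\asymp(n+1)^{-\beta}$. Put
$$v(x,\ell)=1_{\{\ell=0\}}\big(p_1^{-1}1_{\{x_1=1\}}-p_2^{-1}1_{\{x_1=2\}}\big),\qquad w(x,\ell)=\lambda_\ell:=(q^2)_\ell/q_\ell .$$
Both functions are bounded and lie in $\mathcal H$.

By independence, $\bar V=0$ and $J_{v,w}=0$, so the subtracted expression in Theorem 1 vanishes. Also $\bar W=q^2$. In (6), the term $k=1$ equals $-\lambda_1zp$. The terms $k\ge2$ sum to $p\,(z-z^2)\,u\,q^2=zpq$. Hence, for large $n$,
$$\bar\varphi\int v\;w\circ f^n\,d\mu\ge p_1q_{n-2}-\lambda_1p_{n-1}\ge c\,n^{-\beta}.$$
This completes the proof of Theorem 1. ∎

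## 3. Proofs of Theorem 2, Corollary 3 and Theorem 4

Suppose $f^d$ is ergodic. Restrict the sum in (1) to one residue class of $\ell$ modulo $d$, and multiply by $d$. This defines an $f^d$-invariant probability measure that is absolutely continuous with respect to $\mu$, and hence equals $\mu$. So for every residue $r$,
$$\sum_{j\equiv r}\bar V_j=\frac{\bar\varphi}d\int v\,d\mu,\qquad \sum_{j\equiv r}\bar W_j=\frac{\bar\varphi}d\int w\,d\mu.\tag{9}$$
Also, if the coefficients of $G\in\mathcal A$ sum to zero on each residue class, then
$$[z^n](G/\chi)=-\sum_{j>n,\ j\equiv n}G_j.\tag{10}$$

**Proof of Theorem 2.** We may assume that $v,w$ have mean zero and norm at most $1$, and that $n\ge2d$. Let $a=u\bar V$. By Theorem 1, it suffices to bound $\sum_{j\le n}\bar W_ja_{n-j}$.

We have $\chi a=q^{-1}\bar V\in\mathcal A$. Since $q^{-1}$ is a series in $z^d$, (9) shows that the coefficients of $\chi a$ sum to zero on each residue class. Hence
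$$|a_j-a_{j-d}|\le C\omega_j,\qquad |a_j|\le C\Omega_j .$$
The terms with $j>n/2$ therefore contribute at most $C\omega_n\sum_{i\le n}\Omega_i$.

If $j\le n/2$ has residue $r\in\{0,\dots,d-1\}$, then $|a_{n-j}-a_{n-r}|\le Cj\omega_n$. So the remaining terms contribute
$$\sum_{r=0}^{d-1}a_{n-r}\sum_{j\le n/2,\ j\equiv r}\bar W_j+O\Big(\omega_n\sum_{j\le n}j\omega_j\Big).$$
By (9) and doubling, the inner sum is $O(\Omega_n)$, as is $a_{n-r}$. Finally, $\sum_{j\le n}j\omega_j\le\sum_{j\le n}\Omega_j$. ∎

**Proof of Corollary 3.** Assume $\|v\|,\|w\|\le1$ and write
$$\bar V=\bar\varphi\Big(\int v\,d\mu\Big)ze+\chi a,\qquad \bar W=\bar\varphi\Big(\int w\,d\mu\Big)e+\chi b.$$
The support condition on $v$ gives $J_{v,w}(n)=O(\sigma_n)$ and $\sum_{j>n}|\bar V_j|\le\sigma_n$. By (9) and (10), the $a_n$ are bounded and $|a_n|\le\sigma_n$ for $n\ge d$. The same holds for $b_n$ if $w$ is supported in $X$. Now
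$$\bar Vu\bar W=\bar\varphi^2\Big(\int v\,d\mu\int w\,d\mu\Big)ze^2u+q^{-1}\bar W a+\bar\varphi\Big(\int v\,d\mu\Big)q^{-1}ze\,b .$$
The last two terms have coefficients $O(\gamma_n)$, and the term containing $b$ vanishes if $\int v\,d\mu=0$. Since $\omega_n+\sigma_n=O(\gamma_n)$, the result follows from Theorem 1. ∎

Put $A_n=\{(y,\ell)\in\Delta:\ell+n<\varphi(y)\}$. Then
$$J_{v_0,w_0}(n)=\int_{A_n}(v_0\;w_0\circ f^n)\circ\pi\,d\mu_\Delta,\qquad \mu_\Delta(A_n)=\bar\varphi^{-1}\sum_{j\ge n}\mu_Y(\varphi>j).\tag{11}$$
For a CMZ structure, (1) also gives
$$\int_Y\sum_{i<\sigma}1_B\circ f_X^i\,d\mu_Y=\bar\varphi\,\mu(B)\qquad(B\subset X).\tag{12}$$

**Proof of Theorem 4.** By (12) and (NC),
$$\mu_Y(\varphi>n)\le\bar\varphi\,\mu(h>n/2)+\mu_Y(\varphi-h^*>n/2)=O(n^{-\beta}).$$
So Theorem 2 applies with error $O(\zeta_\beta(n))$.

Since $Y\subset X$, we have $\pi^{-1}E_n\subset A_n$. In each column, $A_n$ has $(\varphi-n)^+$ points and $\pi^{-1}E_n$ has at least $(h^*-n)^+$. By Hölder's inequality,
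$$\mu_\Delta(A_n\setminus\pi^{-1}E_n)\le\int_{\{\varphi>n\}}(\varphi-h^*)\,d\mu_Y=O(n^{-\beta+\beta/r}).$$
As $\beta/r<1$, the result follows from (11). ∎

We verify (NC) using estimates of the form
$$\mu(h>m,\ h\circ f_X^j>m)\le Cm^{-\beta-\eta}.\tag{13}$$

**Lemma 10.** *Condition (NC) holds in each of the following cases.*

1. *$\sigma$ has exponential tails, and for every $K$ there are $C,\eta>0$ such that (13) holds for $1\le j\le K\log m$.*
2. *(13) holds for some $\eta>0$ and all $j\ge1$, and $\sigma$ has polynomial tails of sufficiently high order, depending on $\beta$ and $\eta$.*

*Proof.* Let $h^{**}$ be the second largest of the numbers $h\circ f_X^i$, $i<\sigma$, with $h^{**}=0$ if $\sigma=1$. By (12), for any $k$,
$$\mu_Y(h^{**}>m)\le\mu_Y(\sigma>k)+\bar\varphi\sum_{1\le j\le k}\mu(h>m,\ h\circ f_X^j>m).$$
Take $k=K\log m$ with $K$ large in case 1, and $k=m^{\eta/2}$ in case 2. This gives $h^{**}\in L^{r'}$ for some $r'>\beta$; in case 2 we can take $r'=\beta+\eta/4$. Since $\varphi-h^*\le\sigma h^{**}$, Hölder's inequality gives (NC). ∎

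## 4. The stadium

We use the following result from [BMT, Proposition 8.2 and the explicit constant in §8], which rests on [BG]. The stadium has a CMZ structure in which $X$ consists of the first collision of each visit to a semicircle, and
$$\bar\varphi^{-1}\mu_Y(\varphi>n)\sim c_Ln^{-2}.\tag{14}$$
In particular $n\mu_\Delta(A_n)\to c_L$.

By Theorem 2, it suffices to compute $J_{v_0,w_0}(n)$ up to $o(1/n)$. We do this by finding explicit sets of almost vertical orbits that asymptotically fill $A_n$.

### 4.1 Successive crossings

An orbit whose angle with the vertical has tangent $L/(2m)$ crosses the rectangle in $m+O(1)$ collisions. Call $m$ the *length* of this crossing.

Call the following visit to a semicircle a *regular turn* if it consists of one or two collisions, the collisions continue to alternate between the upper and lower halves of the table, and the next crossing has length in $[m/4,4m]$.

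The multiplicative random walk in the next lemma appears in [BG] and [CZ2]. We need its joint law with the starting position, so we give a proof.

**Lemma 11.** *Fix $K$. Start on a straight side, in a crossing of length $m_0$, at distance $sL$ from the end ahead, with $s$ uniform on $(0,1)$. Let $m_1,m_2,\dots$ be the lengths of the subsequent crossings. As $m_0\to\infty$, the first $K$ turns are regular with probability tending to $1$, and*
$$(s,\ m_0/m_1,\dots,m_{K-1}/m_K)\ \to\ (s,g_1,\dots,g_K)$$
*in law. The limit variables are independent, and each $g_j$ is uniform on $(1/3,3)$.*

*Proof.* **One turn.** Let the straight sides lie on the lines $y=\pm1$. Describe an almost vertical directed line near one end of the rectangle by $(\xi,a)$. Here $\xi$ is the signed distance beyond that end at which it meets the line $y=\pm1$ ahead of it, and $a$ is its outward horizontal displacement per unit of vertical travel.

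If $\xi<0$, the particle hits a straight side. If $\xi>0$, it hits the semicircle at a point where the normal is tilted by $\xi$ to first order. Reflection in the circle is a map that is analytic near $(0,0)$, with expansion
$$(\xi,a)\mapsto(2a-3\xi,\ a-2\xi)+O(\xi^2+a^2).$$

A turn begins at $(2at,a)$, where $a=L/(2m)$ and $t\in(0,1)$ is called the *phase*. To first order in $a$, one reflection gives $a(2-6t,\,1-4t)$, and two reflections give $a(10t-4,\,8t-3)$.

Fix a small $\varepsilon>0$ and let
$$I_\varepsilon=[\varepsilon,\tfrac13-\varepsilon]\cup[\tfrac13+\varepsilon,1-\varepsilon].$$
For $t\in I_\varepsilon$ and small $a$, the turn is regular. It has two collisions if $t<1/3$ and one if $t>1/3$. The outgoing line is analytic in $(a,t)$ and vanishes at $a=0$. It can therefore be written as $(-2aGH,-aG)$, with $G,H$ analytic near $\{0\}\times I_\varepsilon$ and
$$G(0,t)=g(t):=\begin{cases}3-8t&t<1/3,\\4t-1&t>1/3.\end{cases}$$
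The next length and phase are
$$\tilde m=m/G,\qquad \tilde t=H-\tilde m\pmod 1.$$
The function $g$ sends Lebesgue measure on $(0,1)$ to the constant density $\frac18+\frac14=\frac38$ on $(1/3,3)$.

**Iteration.** A *standard curve of size $N$* is a $C^1$ graph $t\mapsto(m(t),t)$ over $(0,1)$ with $m(1/2)=N$ and $|dm/dt|\le2$. It carries Lebesgue measure in $t$. Along such a curve, uniformly on $I_\varepsilon$,
$$\frac{d\tilde m}{dt}=-N\frac{g'(t)}{g(t)^2}+O(1),\qquad \frac{dH}{dt}=O(1).$$
Since $|g'|\ge4$, the set $I_\varepsilon$ splits, apart from measure $O(1/N)$, into intervals of length $O(1/N)$ that $\tilde t$ maps bijectively onto $(0,1)$. On each such interval:

* $d\tilde m/d\tilde t=-1+O(1/N)$, so the image is a standard curve of size at least $N/4$;
* $d\tilde t/dt$ is constant up to a factor $1+O(1/N)$;
* $m/\tilde m$ is within $O(1/N)$ of the value of $g$ at the midpoint.

Let $\Psi$ be a bounded Lipschitz function of the first $K$ ratios. Consider its integral over the part of a standard curve where the first $K$ turns are regular. We claim that this tends to $\mathbb E\Psi(g_1,\dots,g_K)$ as $N\to\infty$, uniformly over curves and over $\Psi$ of bounded Lipschitz norm.

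The case $K=0$ is trivial. For the induction step, freeze the first ratio on each of the intervals above, and apply the case $K-1$ to the image curve. The result is a Riemann sum for $\int_{I_\varepsilon}\mathbb E\Psi(g(t),g_2,\dots,g_K)\,dt$. Let $N\to\infty$ and then $\varepsilon\to0$. This proves the claim.

Finally, the first phase is $-sm_0$ modulo $1$. Apart from measure $O(1/m_0)$, the range of $s$ splits into intervals of length $1/m_0$, each mapped affinely onto a standard curve with $m\equiv m_0$. Applying the claim on each interval gives joint convergence with $s$. ∎

### 4.2 Proof of Theorem 5(a)

Let $n\to\infty$ with fixed parity, and put $\tau=n/m_0$. Liouville measure is $\cos\phi\,dr\,d\phi/(4(\pi+L))$, where $\tan|\phi|=L\tau/(2n)$. So for each of the two sides and each of the two directions, uniformly for bounded $\tau$,
$$n\,d\mu=(c_*+o(1))\,ds\,d\tau,\qquad c_*=\frac{L^2}{8(\pi+L)}.$$

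Fix $K$ and $\varepsilon>0$. Let $B_n$ be the set of points on the straight sides such that $\varepsilon\le\tau\le1/\varepsilon$, the first $K+1$ turns are regular, and turn $K+1$ begins after time $n$.

**The integral over $B_n$.** By Lemma 11, the ratios $m_k/m_0$ converge jointly in law to $r_k=(g_1\cdots g_k)^{-1}$, independently of $s$. Moreover
$$\mathbb Er_k=\lambda^k,\qquad\lambda=\frac38\int_{1/3}^3\frac{dg}g=\frac34\log3<1 .$$

In the limit, time $n$ falls in the initial crossing if $\tau<s$. The particle is then at distance $(s-\tau)L$ from the end ahead. Time $n$ falls in crossing $k\ge1$, with a fraction $s'\in(0,1)$ of that crossing completed, if
$$\tau=s+r_1+\dots+r_{k-1}+s'r_k.$$
The boundaries between these cases have measure zero. A particle starting on side $\pm$ is on side $\pm(-1)^n$ at time $n$, and its angle with the vertical is $O(1/n)$. So Lemma 11 and dominated convergence in $\tau$ give the limit of $n\int_{B_n}v_0\;w_0\circ f^n\,d\mu$.

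Now let $\varepsilon\to0$ in this limit, and fix the starting side. For $k=0$, the two directions together cover each pair of initial and final positions exactly once. They contribute $c_*v_\pm w_{\pm(-1)^n}$. For $k\ge1$, substitute $d\tau=r_k\,ds'$. Each direction then contributes $c_*\lambda^kv_\pm w_{\pm(-1)^n}$.

Since $c_*(1+2\sum_{k\ge1}\lambda^k)=c_*\frac{1+\lambda}{1-\lambda}=c_L/2$, we obtain
$$\lim_{K\to\infty}\lim_{\varepsilon\to0}\lim_{n\to\infty}n\int_{B_n}v_0\;w_0\circ f^n\,d\mu=\frac{c_L}2\sum_\pm v_\pm w_{\pm(-1)^n}.\tag{15}$$
With the integrand replaced by $1$, the same computation gives $n\mu(B_n)\to c_L$ in this iterated limit.

**Comparison with $A_n$.** Suppose $(y,\ell)\in\pi^{-1}B_n\setminus A_n$. Then the orbit reaches $Fy\in X$ within $n$ steps, so $Fy$ begins one of the first $K$ turns. The full crossings before and after this turn avoid $X$, and each contains at least $\varepsilon'n$ collisions, where $\varepsilon'=\varepsilon'(K,\varepsilon)>0$. Hence $\varphi(y)\ge\varepsilon'n$ and $\varphi(Fy)\ge\varepsilon'n$.

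For each $y$ there are at most $n$ possible values of $\ell$. By (5) and (14),
$$\mu_\Delta(\pi^{-1}B_n\setminus A_n)\le Cn\,\mu_Y(\varphi\ge\varepsilon'n)^2=O(n^{-3}).$$
It follows that
$$n\,\mu_\Delta(A_n\,\triangle\,\pi^{-1}B_n)=n\mu_\Delta(A_n)-n\mu(B_n)+O(n^{-2}).$$
This tends to $c_L-c_L=0$ in the iterated limit. Theorem 5(a) now follows from (11), (15) and Theorem 2. ∎

## 5. Cusps, flowers and Hu–Vaienti maps

The tables in Theorem 5(b) and (c) have CMZ structures in which $\sigma$ has exponential tails and $\mu(h>n)=O(n^{-\beta})$, with $\beta=3$ for flowers. See [BMT, §8] and [CM, Z, CZ1].

We also use the following known estimate. For every $K$ there are $a,a'\in(0,1)$ and $C$ such that
$$\mu\big(h=N,\ h\circ f_X^j>N^a\text{ for some }1\le j\le K\log N\big)\le CN^{-a'}\mu(h=N).\tag{16}$$
This is the estimate used to remove logarithms from the upper bounds in [CZ2] for ordinary cusps, in [Z] for flat cusps, and in [BK, §3.4 and §5] for flowers.

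Let $1\le j\le K\log m$. Splitting according to whether $h\le m^{1/a}$, we get from (16) that
$$\mu(h>m,\ h\circ f_X^j>m)\le Cm^{-a'}\mu(h>m)+\mu(h>m^{1/a}).$$
So Lemma 10 and Theorem 4 apply. It remains to evaluate the main term, which by Kac's formula is
$$\int_{E_n}v_0\;w_0\circ f^n\,d\mu=\int_{\{h>n\}}\ \sum_{0\le\ell<h-n}v_0\circ f^\ell\;w_0\circ f^{\ell+n}\,d\mu.\tag{17}$$

### 5.1 Proof of Theorem 5(b)

For these tables, long excursions from $X$ coincide with long series of collisions in a cusp, up to a bounded number of collisions at either end. The limiting shape of such a series is known [CM, BCD1, JZ]. We derive the form we need.

The collisions alternate between the two walls. Their abscissae $s_j$ and outgoing angles $\psi_j$ satisfy
$$\psi_j-\psi_{j-1}=2\arctan z'_\pm(s_j),\qquad s_{j+1}-s_j=\big(z_\pm(s_j)+z_\mp(s_{j+1})\big)\tan\psi_j .$$
Let $s_*=\min_j s_j$ and $\delta_*=(C_++C_-)s_*^{b-1}$. At the deepest collision $\psi$ changes sign, so there $\psi=O(\delta_*)$.

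Use the variables $\xi=s/s_*$ and $\psi$. On compact subsets of $\{\xi>0,\ |\psi|<\pi/2\}$, two collisions make one Euler step of size $2\delta_*$, with error $o(\delta_*)$, for the system
$$\dot\xi=b^{-1}\xi^b\tan\psi,\qquad\dot\psi=\xi^{b-1}.$$
The solution through $(1,0)$ satisfies $\xi^b\cos\psi=1$ and $\dot\psi=\cos^{-1/\beta}\psi$. By Gronwall's inequality, as $s_*\to0$ the orbit follows this solution uniformly while $|\psi|\le\pi/2-\varepsilon$.

Every collision increases $\psi$ by at least $c\delta_*$. So only $O(\varepsilon/\delta_*+1)$ collisions of the series lie outside this range. Letting $\varepsilon\to0$, we obtain, uniformly as $s_*\to0$,
$$h\sim I/\delta_*,\qquad \Lambda(\psi_j)=j/h+o(1).\tag{18}$$
Moreover, all but $o(h)$ of the collisions occur at distance $o(1)$ from the vertex.

An excursion with $s_*<s$ crosses the vertical segment at $s$ inward exactly once. Invariance of $\cos\phi\,dr\,d\phi$ therefore gives
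$$\mu(x\in X:s_*<s)=\frac{z_+(s)+z_-(s)}{|\partial Q|}\sim\frac{(C_++C_-)s^b}{b\,|\partial Q|}.$$
Together with (18), this gives $\mu(h>n)\sim\kappa n^{-\beta}$.

By (18), continuity of $v$ and $w$, and alternation of the walls, the sum in (17) equals $h\,(\Theta_n(n/h)+o(1))$, uniformly on $\{h>n\}$. Here
$$\Theta_n(\tau)=\frac12\sum_\pm\int_0^{1-\tau}v_\pm(t)\,w_{\pm(-1)^n}(t+\tau)\,dt .$$
This function is continuous and depends on $n$ only through its parity.

For $0<\tau\le1$, the tail asymptotic gives
$$n^{\beta-1}\int_{\{h>n/\tau\}}h\,d\mu\to\frac{\beta\kappa}{\beta-1}\,\tau^{\beta-1}.$$
Thus the image of the measure $n^{\beta-1}h1_{\{h>n\}}d\mu$ under $n/h$ converges weakly to $\beta\kappa\,\tau^{\beta-2}d\tau$ on $[0,1]$. So (17) equals
$$\beta\kappa\,n^{1-\beta}\int_0^1\tau^{\beta-2}\Theta_n(\tau)\,d\tau+o(n^{1-\beta}).$$
Substituting $t'=t+\tau$ gives the stated formula. If there are several cusps, split (17) according to the cusp visited. ∎

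### 5.2 Proof of Theorem 5(c)

Here $X$ contains the dispersing collisions and one end collision of each series on a focusing arc. So, up to measure $O(n^{-3})$, $E_n$ is the set of points whose iterates $0,\dots,n$ all lie on one arc $\Gamma_i$.

On $\Gamma_i$, the angle $\psi$ with the tangent is conserved, and each collision advances by arclength $2r_i\psi$. Since the arc is shorter than a semicircle, the collisions move monotonically along it. Such orbit segments are therefore parametrised by their endpoints $(x,x')\in\Gamma_i\times\Gamma_i$, with $\psi=|x'-x|/(2r_in)$. In these coordinates,
$$d\mu=\frac{\sin\psi\,dx\,d\psi}{2|\partial Q|}=(1+o(1))\,\frac{|x'-x|}{8|\partial Q|\,r_i^2\,n^2}\,dx\,dx'.$$
Since $\psi\to0$ uniformly, the result follows from Theorem 4 and continuity of $v$ and $w$. ∎

### 5.3 Proof of Theorem 6

Put $\beta=k/\gamma$. Here $X$ is the complement of a ball about $0$. We use the following facts from [BMT, Lemma 6.2, Proposition 6.4 and its proof]:

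* there are CMZ structures in which $\sigma$ has polynomial tails of any prescribed order;
* $\mu(h>n)\asymp n^{-\beta}$;
* the density of $\mu$ on $X$ is bounded above and below.

Let $f_1^{-1}$ be the inverse branch fixing $0$. The expansion of $f$ gives $|f_1^{-1}x|^{-\gamma}=|x|^{-\gamma}+\gamma+o(1)$ as $x\to0$. Hence, uniformly over the points $x\in X$ at which orbits leave the ball,
$$|f_1^{-i}x|^\gamma\sim\frac1{\gamma i},\qquad |\det Df_1^{-i}(x)|=i^{-(k+\gamma)/\gamma+o(1)}=i^{-\beta-1+o(1)}.\tag{19}$$

Every $f_X$-preimage of $x$ with return time $i+1\ge2$ is an $f$-preimage of $f_1^{-i}x$. There are boundedly many of these, and $|\det Df|\ge1$ because $f$ is noncontracting. So the transfer operator $R_X$ of $(f_X,\mu|_X)$ satisfies
$$|R_X1_{\{h>m\}}|_\infty\le C\sum_{i\ge m}i^{-\beta-1+o(1)}\le Cm^{-\beta/2}.$$
Since $R_X$ is a contraction on $L^\infty$, for every $j\ge1$ we have
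$$\mu(h>m,\ h\circ f_X^j>m)=\int_{\{h>m\}}R_X^j1_{\{h>m\}}\,d\mu\le Cm^{-3\beta/2}.$$

Thus Lemma 10 and Theorem 4 apply. Since $\mu(E_n)=\sum_{j\ge n}\mu(h>j)\asymp n^{1-\beta}$, the upper bound follows.

By (19), $|f^\ell x|\le C(h(x)-\ell)^{-1/\gamma}$ for $x\in X$ and $1\le\ell<h(x)$. If $w$ is continuous at $0$, the sum in (17) is therefore $(h-n)\,v_0(0)w_0(0)+o(h)$, uniformly on $\{h>n\}$. Integrating, and using $\int_{\{h>n\}}h\,d\mu=O(n^{1-\beta})$, completes the proof. ∎
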